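\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\HH}{\mathcal H}
\newcommand{\ve}{\varepsilon}
\newcommand{\dn}{\partial_t^{\perp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title[Curve Shortening Flow in a Brownian Velocity Field]{Regularity and Ergodicity of Curve Shortening Flow in a Brownian Velocity Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Stochastic mean curvature flow, Grayson's theorem, stochastic flows, exponential mixing.}

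\begin{abstract}
We consider embedded plane curves which move by their curvature while being carried by a velocity field that is smooth in space and white in time. No graph structure, convexity or smallness of the noise is assumed. We prove the Gage--Hamilton--Grayson theorem for this flow: a closed curve stays smooth and embedded, and can disappear only in a round point. An arc pinned at the boundary of a convex container $D$ exists for all time. For incompressible fields, the set of all such arcs is mapped into a compact set after the deterministic time $|D|/2\pi$, and not before. For fields that are incompressible in the mean we obtain exponential synchronization and mixing, uniformly in the initial arc and without any non-degeneracy of the noise.
\end{abstract}

\maketitle

\section{Introduction}

\noindent An interface between two phases in the plane relaxes by curve shortening flow. The central fact about this flow is the theorem of Gage--Hamilton \cite{GH} and Grayson \cite{Gr} that an embedded closed curve remains smooth until it shrinks to a round point. A counterpart for arcs with fixed ends is due to Huisken \cite{Hu2}, see also \cite{ALT}. If the medium is stirred by a Brownian velocity field, the points of the interface obey, up to tangential motion,
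\begin{equation}\label{model}
dX=\vec\kappa\,dt+\xi_0(X)\,dt+\sum_{k\ge1}\xi_k(X)\circ dB^k_t .
\end{equation}
The field stretches and folds the curve, and the curvature works against this. One wants to know whether the interface stays regular and embedded, and whether it reaches a statistical equilibrium.

Yip \cite{Yip} constructed weak solutions of this model by a splitting scheme, and R\"oger and Weber \cite{RW} proved tightness for its Allen--Cahn approximation. These methods do not give uniqueness or smoothness. Es-Sarhir and von Renesse \cite{ER} treated pinned graphs in a vertical field,
\begin{equation}\label{graph}
du=\frac{u_{xx}}{1+u_x^2}\,dt+\sum_k\phi_k(x,u)\,dB^k_t .
\end{equation}
They proved well-posedness and, for additive noise, ergodicity. A polynomial rate followed in \cite{ERS}; see \cite{Sr} for a recent account. A general field overturns graphs, and the monotone operator structure used in these papers is then lost. For the related model with noise acting in the normal direction, there are viscosity solutions \cite{LS}, regular solutions for short times \cite{Fu,DLN,XZ}, and global solutions for graphs \cite{DG,DHR,WZ}.

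\smallskip
Here we answer both questions for \eqref{model}, with arbitrary embedded initial curves and spatially smooth fields of any strength. We first show that, almost surely, a closed curve stays smooth and embedded throughout its lifespan $T$, and shrinks to a round point if $T<\infty$ (Theorems \ref{main} and \ref{grayson}). An arc joining two boundary points of a smooth uniformly convex container $D$ exists for all time, provided that the field is tangent to $\partial D$ and vanishes at the two points.

Our second result is that the flow of arcs comes down from infinity. Let $T_*$ be the lifespan of the closed curve which starts from $\partial D$. For $t>T_*$ the solutions at time $t$, taken over \emph{all} initial arcs, form a relatively compact set of embedded $C^2$ arcs. For $t<T_*$ even their lengths are unbounded (Theorem \ref{down}). If the field is divergence free, then
\[
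T_*=|D|/2\pi\qquad\text{almost surely},
\]
so no amount of stirring delays or hastens this regularization. To our knowledge the statement is new even without noise.

Finally we prove that the arcs have a unique invariant measure, and that all of them synchronize at an exponential rate (Theorem \ref{ergodic}). The only further assumption is that the field is \emph{incompressible in the mean},
\begin{equation}\label{M}
\dv\bar\xi=0,\qquad\text{where}\quad \bar\xi:=\xi_0+\tfrac12\sum_{k\ge1}\xi_k\dv\xi_k .
\end{equation}
This holds for all divergence free fields. It also holds for the multiplicative It\^o noise in \eqref{graph}, for which $\xi_k=(0,\phi_k)$ and $\xi_0=-\frac12\sum_k(0,\phi_k\partial_y\phi_k)$. The field must respect the container, however, so additive noise on an infinite strip is not a special case. For divergence free fields the length of the stationary interface has finite moments of every order.

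\smallskip
As in \cite{Ku,RW}, we remove the noise with the stochastic flow. This leads to an anisotropic curvature flow whose coefficients are only H\"older continuous in time, so the theory for smooth coefficients \cite{An,Oa} does not apply. We show that Huisken's distance comparison \cite{Hu2} can be carried out without differentiating the coefficients in time. For the second result we show that lengths can be unbounded only inside the evolving curve $\partial D$. This is a parabolic relative of White's principle for area blow-up sets \cite{Wh}, proved with cut-off functions of the kind used in \cite{Ec}. Regularization after a waiting time determined by an area was discovered by Sobnack and Topping for deterministic graphs and curves with radial ends \cite{ST1,ST2}, by a different method. The use of an order to obtain synchronization is standard, cf.\ \cite{FGS}. Our rate comes from the Gauss--Bonnet formula and a boundary Harnack inequality.

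\section{Well-Posedness of Curve Shortening Flow along a H\"older Path of Diffeomorphisms}

\subsection{\sc Global solutions for embedded initial curves}
This section is deterministic. Let $D\subset\R^2$ be a bounded convex domain whose boundary is smooth and has positive curvature, and fix $p\ne q$ on $\partial D$. Let $\X$ be the set of embedded $C^2$ arcs from $p$ to $q$ which lie in $D$ apart from their ends and are not tangent to $\partial D$ there. With the $C^2$ topology of constant speed parametrizations on $[0,1]$, this is a Polish space. We write $L(\Gamma)$ for the length of a curve $\Gamma$.

Let $(\Phi_t)_{t\ge0}$ be smooth diffeomorphisms of $\R^2$ with $\Phi_0=\mathrm{id}$. We use the following assumptions, the first of them throughout.
\begin{itemize}
\item[(H1)] (Regularity) The derivatives $\nabla^j\Phi_t(x)$, $j\ge0$, are H\"older continuous in $t$ with a common positive exponent, locally uniformly in $(t,x)$.
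\item[(H2)] (Growth) For every $S$ there is $C$ such that $|(\nabla\Phi_t(x))^{-1}|^3\,|\nabla^2\Phi_t(x)|\le C(1+|x|)$ for $t\le S$.
\item[(H3)] (Container) $\Phi_t(D)=D$, $\Phi_t(p)=p$ and $\Phi_t(q)=q$ for all $t$.
\end{itemize}

\begin{definition}\label{def}
A family $(\Gamma_t)_{0\le t<T}$ of immersed curves, closed or with ends $p,q$, is a \emph{solution} if $\gamma_t:=\Phi_t^{-1}(\Gamma_t)$ has a regular parametrization $\gamma(u,t)$ with the following properties. The maps $\gamma,\partial_u\gamma$ are continuous for $t\ge0$, the maps $\partial_u^2\gamma,\partial_t\gamma$ are continuous for $t>0$, and $\nabla\Phi_t(\gamma)\,\partial_t\gamma-\vec\kappa_{\Gamma_t}$ is tangent to $\Gamma_t$ for $t>0$.
\end{definition}

\begin{theorem}\label{main}
{\rm(i)} Let $\Gamma_0$ be a closed embedded $C^2$ curve. Assume either {\rm(H2)}, or {\rm(H3)} and $\Gamma_0\subset\bar D$. There is a unique maximal solution $(\Gamma_t)_{t<T}$. It is embedded, and smooth in space for $t>0$. If $T<\infty$, there is $z\in\R^2$ such that
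\[
\frac{\Gamma_t-\Phi_t(z)}{\sqrt{2(T-t)}}\longrightarrow S^1\quad\text{in $C^2$ as }t\uparrow T .
\]
{\rm(ii)} Assume {\rm(H3)}. For every $\Gamma_0\in\X$ there is a unique solution, defined for all $t\ge0$. It stays in $\X$, and the map $\Gamma_0\mapsto\Gamma_t$ is continuous on $\X$.
\end{theorem}

Let $s$, $\tau$, $\nu$, $\vec\kappa=\kappa\nu$ and $V$ denote the arclength, unit tangent, unit normal, curvature vector and normal velocity of the pulled back curve $\gamma_t$. Since $\partial_s^2\Phi_t(\gamma)=\nabla\Phi_t\,\vec\kappa+\nabla^2\Phi_t(\tau,\tau)$, the equation in Definition \ref{def} reads
\begin{equation}\label{eq}
V\nu=m\,\vec\kappa+F^\perp ,
\end{equation}
where $F^\perp=F-\la F,\tau\ra\tau$ and
\[
m(t,x,\tau)=|\nabla\Phi_t(x)\tau|^{-2},\qquad F(t,x,\tau)=m\,(\nabla\Phi_t(x))^{-1}\nabla^2\Phi_t(x)(\tau,\tau).
\]
Both $m$ and $F^\perp$ are \emph{even} in $\tau$. Hence two pieces of solutions which are graphs over the same segment satisfy the same scalar equation, whatever their orientations. Their difference solves a linear parabolic equation, to which the strong maximum principle and Hopf's lemma apply.

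Put $\dn=\partial_t-\la\partial_t\gamma,\tau\ra\partial_s$ and $\HH=\dn-m\partial_s^2$. For a function $\rho(x,t)$ restricted to a solution, the curvature terms cancel:
\begin{equation}\label{Hrho}
\HH\rho=\partial_t\rho+\la\nabla\rho,F^\perp\ra-m\,\nabla^2\rho(\tau,\tau).
\end{equation}
Thus $\HH\rho$, like $\partial_s\rho=\la\nabla\rho,\tau\ra$, is a function of $(t,x,\tau)$ which does not depend on the solution.

Replacing $\Phi_t$ by $\Phi_t\circ\Phi_{\bar t}^{-1}$ changes $\gamma_t$ by a fixed diffeomorphism, leaves $\Gamma_t$ unchanged, and makes $m=1$ at the \emph{reference time} $\bar t$. Fix $\ve=1/100$. On a short time interval around $\bar t$, and on any given large ball, we then have
\begin{equation}\label{window}
|m-1|\le\ve,\qquad m\text{ and }\sqrt m\text{ are $\ve$-Lipschitz in }\tau .
\end{equation}
We call such an interval of length at most one, together with these coordinates, a \emph{window}. A compact time interval is covered by finitely many windows, and a change of window distorts lengths and distances by bounded factors. Constants $C$ may depend on $\Phi$, the window and the ball. In a window,
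\begin{equation}\label{length}
-\kappa V\le-(1-2\ve)\kappa^2+C,\qquad \frac{d}{dt}L(\gamma_t)=-\int\kappa V\,ds\le-\frac12\int\kappa^2ds+CL(\gamma_t).
\end{equation}

We begin with the local theory, which is standard.

\begin{lemma}\label{local}
Let $\gamma_*$ be an immersed $C^{1,1/2}$ curve, closed or with ends $p,q$, and let $R,S<\infty$. There are a $C^1$ neighbourhood $\mathcal U$ of $\gamma_*$, a smooth curve $\sigma$ and numbers $\delta,\beta>0$ with the following property. For $t_0\le S$ and every initial curve in $\mathcal U$ of $C^{1,1/2}$ norm at most $R$, equation \eqref{eq} has a unique solution on $[t_0,t_0+\delta]$. It is the normal graph over $\sigma$ of a function $v(x,t)$. Uniformly in the data, $v$ and $v_x$ are bounded in $C^{\beta,\beta/2}$, and $v$ is bounded in $C^{2+\beta,1+\beta/2}$ on $\{t\ge t_0+\delta'\}$ for every $\delta'>0$.
\end{lemma}

\begin{proof}
Take for $\sigma$ a mollification of $\gamma_*$, with the same ends in the case of arcs. For normal graphs over $\sigma$, \eqref{eq} becomes
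\begin{equation}\label{scalar}
v_t=a(t,x,v,v_x)\,v_{xx}+b(t,x,v,v_x),
\end{equation}
with periodic or zero boundary conditions. Here $a>0$ and $b$ are smooth in $(x,v,v_x)$ and H\"older continuous in $t$. Cut them off outside a neighbourhood of the initial values of $(v,v_x)$, so that $a$, $1/a$ and $b$ are bounded. After odd reflection of $v$ at the ends, $w=v_x$ is a periodic weak solution of $w_t=(aw_x+b)_x$. The De Giorgi--Nash estimate bounds $w$, and hence $v$, in a H\"older space up to $t=t_0$. The Schauder estimates and the Leray--Schauder theorem now give a solution with the stated bounds, cf.\ \cite[Chapters III, IV, VI]{LSU}. The H\"older bound shows that the cut-off is inactive for a time $\delta$.

The Schauder estimate on cylinders of radius comparable to $\sqrt{t-t_0}$ gives $|v_{xx}|\le C(t-t_0)^{-1/2}$. Any other solution is a graph over $\sigma$ for a short time. Its difference from $v$ solves a linear equation whose zero order coefficient is $O((t-t_0)^{-1/2})$. This is integrable in time, so the maximum principle gives uniqueness.
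\end{proof}

Differentiating \eqref{scalar} in $x$ shows that closed solutions are smooth in space for $t>0$, and up to $t=0$ if the initial curve is smooth. The uniform bounds and uniqueness also give \emph{continuous dependence}. Namely, suppose that a solution exists on $[0,S]$, and approximate its initial curve in $C^2$ and the path $\Phi$ in the H\"older norms of (H1). Then the approximating solutions eventually exist on $[0,S]$. They converge in $C^1$ uniformly on $[0,S]$, and in $C^2$ locally uniformly on $(0,S]$.

Let $h$ be a smooth function with $|\nabla h|\le1$ which is positive in $D$, negative outside $\bar D$, equal to the signed distance near $\partial D$ and constant near infinity. On an arc, let $s$ and $s'$ be the arclengths measured from $p$ and from $q$.

\begin{lemma}\label{boundary}
Assume {\rm(H3)}. Given a window and $L_0<\infty$, there is $\bar\eta>0$ such that the following holds for immersed solutions with ends $p,q$ and length at most $L_0$. If $h\ge\eta ss'$ at a time $t_0$, where $0\le\eta\le\bar\eta$, then
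\[
h\ge\bigl(\eta+\bar\eta(t-t_0)\bigr)ss'
\]
at all later times of the window. A closed solution which starts in $\bar D$ lies in $D$ at all later times.
\end{lemma}

\begin{proof}
Let $x\in\partial D$ and let $\tau$ be tangent to $\partial D$ at $x$. Then \eqref{Hrho} and (H3) give
\[
\HH h=\la\nabla h,\,m\vec\kappa_{\partial D}(x)+F\ra=\la\nabla h,\,(\nabla\Phi_t)^{-1}\vec\kappa_{\partial D}(\Phi_t(x))\ra>0,
\]
because $\vec\kappa_{\partial D}$ points strictly inwards. By compactness, $\HH h\ge c_0>0$ whenever $|h|+|\partial_sh|\le c_0$, for some $c_0$.

Put $g=(\eta+\bar\eta(t-t_0))ss'$. By \eqref{length}, $\dn s=-\int_0^s\kappa V\le Cs$, and likewise for $s'$. Since $\partial_s^2(ss')=-2$, each of $g$, $|\partial_sg|$ and $\HH g$ is at most $C\bar\eta(1+L_0^2)$. Choose $\bar\eta$ so that this is less than $c_0/3$. The function $h-g$ vanishes at the ends. Suppose that it reaches the value $-\delta$ for a first time, where $0<\delta<c_0/3$. At that point $\partial_sh=\partial_sg$ and $|h|+|\partial_sh|\le c_0$, whereas $\HH h\le\HH g<c_0$. This is a contradiction. For closed curves take $g=\bar\eta(t-t_0)$.
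\end{proof}

For two points of an embedded curve let $d$ be their distance, and let $\ell,\ell'$ be the lengths of the two subarcs joining them. For arcs we set $\ell'=\infty$. Define $\psi$ by $1/\psi=1/\ell+1/\ell'$, so that $\frac12\min(\ell,\ell')\le\psi\le\min(\ell,\ell')$.

\begin{lemma}\label{chord}
Consider a solution in a window, and let $0<\omega_0<\ve$. Suppose that $\inf d/\psi>\omega_0$ at time $t_0$. For an arc, suppose also that $d/\psi>\omega_0$ at all times for the pairs which contain an end. Then $d/\psi\ge\omega_0e^{-C_1(t-t_0)}$ at all later times of the window, where $C_1$ does not depend on the solution.
\end{lemma}

\begin{proof}
Near the diagonal $d/\psi\ge d/\ell$, and $d/\ell\to1$. It therefore suffices to prove that
\begin{equation}\label{goal}
\dn\log(d/\psi)\ge-C
\end{equation}
at every pair of distinct interior points $x_1,x_2$ where $d/\psi$ attains a spatial minimum $\omega\le\ve$. Here $\dn$ acts on both points. Let $\ell$ be the length of the subarc running from $x_1$ to $x_2$, and put $e=(x_2-x_1)/d$.

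The function $d-\omega\psi$ has minimum zero at this pair. Its first derivatives vanish, so $\la e,\tau_1\ra=\la e,\tau_2\ra=:k$ with $|k|\le\omega$. Hence
\[
\tau_i=ke+\sigma_i\sqrt{1-k^2}\,e^\perp,\qquad\sigma_i=\pm1 .
\]
Moving the two points along the curve with speeds $a_1,a_2$, the second derivative test gives
\[
0\le\la e,a_2^2\vec\kappa_2-a_1^2\vec\kappa_1\ra+\frac{(a_2\sigma_2-a_1\sigma_1)^2}{d}+\frac{2\omega(a_2-a_1)^2}{\ell+\ell'} .
\]
Choose $a_i=\sigma_i\sqrt{m_i}$ and use \eqref{eq} and $d=\omega\psi$. This yields
\begin{equation}\label{loss}
-\dn\log d\le\frac{(\sqrt{m_2}-\sqrt{m_1})^2}{d^2}+\frac{2(\sigma_2\sqrt{m_2}-\sigma_1\sqrt{m_1})^2}{\ell\ell'}+\frac{|F_2^\perp-F_1^\perp|}{d}.
\end{equation}
Let $\theta\in[0,\pi]$ be the angle between $\tau_1$ and $\tau_2$. The integral of $\kappa^2$ over the subarc of length $\ell$ is at least $\theta^2/\ell$, and likewise for $\ell'$. By \eqref{length},
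\begin{equation}\label{gain}
-\dn\log\psi\ge(1-2\ve)\theta^2Q-C,\qquad Q:=\psi\Bigl(\frac1{\ell^3}+\frac1{\ell'^3}\Bigr)=\frac1{\ell^2}-\frac1{\ell\ell'}+\frac1{\ell'^2}.
\end{equation}
Note that $Q\ge1/(\ell\ell')$ and $Q\ge1/(4\psi^2)$.

If $\sigma_1=\sigma_2$, then $\tau_1=\tau_2$. Thus $|\sqrt{m_2}-\sqrt{m_1}|+|F_2^\perp-F_1^\perp|\le Cd$, and the right side of \eqref{loss} is bounded because $d^2\le\ell\ell'$. This gives \eqref{goal}.

If $\sigma_1=-\sigma_2$, then $|\tau_1+\tau_2|\le2\omega$. By evenness in $\tau$ and \eqref{window},
\[
|\sqrt{m_2}-\sqrt{m_1}|\le2\ve\omega+Cd,\qquad|F_2^\perp-F_1^\perp|\le C(\omega+d).
\]
The right side of \eqref{loss} is therefore at most
\[
\frac{8\ve^2}{\psi^2}+\frac{8(1+\ve)}{\ell\ell'}+\frac C\psi+C\le(32\ve^2+8+9\ve)Q+C'\le8.1\,Q+C'.
\]
On the other hand $\theta\ge\pi-2\arcsin\ve>3.1$, so the right side of \eqref{gain} is at least $9Q-C$. Again \eqref{goal} follows.
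\end{proof}

\begin{lemma}\label{liouville}
Let $(\Sigma_t)_{t\le0}$ be an ordinary curve shortening flow of complete connected curves without ends and with bounded curvature. Suppose that the intrinsic distance on $\Sigma_t$ is at most a fixed multiple of the Euclidean distance. Then $\Sigma_t$ is a static line or a shrinking circle.
\end{lemma}

\begin{proof}
If the curves are closed, let $(x_0,t_0)$ be the round point in which they disappear \cite{GH,Gr}. Otherwise let $t_0=0$ and $x_0\in\Sigma_0$. Put $\tilde\Sigma_t=(\Sigma_t-x_0)/\sqrt{t_0-t}$ and $\Theta(t)=\int_{\tilde\Sigma_t}G\,ds$, where $G=(4\pi)^{-1/2}e^{-|x|^2/4}$. As $t\uparrow t_0$, $\Theta$ tends to $\sqrt{2\pi/e}>1$ in the closed case and to $1$ otherwise. Huisken's monotonicity formula \cite{Hu1} states that
\[
\Theta'(t)=-\frac1{t_0-t}\int_{\tilde\Sigma_t}|\vec\kappa+x^\perp/2|^2\,G\,ds .
\]
By the distance hypothesis, $\Theta$ is bounded. So the last integral tends to zero along a sequence $t_j\to-\infty$. Since $\Theta\ge1$, the curves $\tilde\Sigma_{t_j}$ meet a fixed ball. Their arclength parametrizations, based in this ball, are locally bounded in $W^{2,2}$. A subsequence converges locally in $C^1$ to a solution of $\vec\kappa=-x^\perp/2$. By the distance hypothesis the limit is properly embedded, and the integrals of $G$ converge.

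On the limit $\kappa e^{-|x|^2/4}$ is constant and $|\kappa|\le|x|/2$. So it is either a line through the origin or compact, and in the latter case it is the circle of radius $\sqrt2$ by \cite{AL}. The circle cannot occur if $\Sigma_t$ is noncompact. The line cannot occur if $\Sigma_t$ is closed, because $\Theta$ is nonincreasing. In both cases $\Theta$ is constant. Hence every $\tilde\Sigma_t$ solves $\vec\kappa=-x^\perp/2$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{local} gives a unique maximal immersed solution on $[0,T)$, depending continuously on the data. Under (H2) we have $|F|\le C(1+|x|)$, and $\la x,\vec\kappa\ra\le0$ where $|x|$ is maximal. So closed solutions stay bounded in bounded time. Under (H3) the solutions stay in $\bar D$ by Lemma \ref{boundary}.

\textbf{Step 1.} On any bounded time interval within $[0,T)$ we proceed through finitely many windows. The length is bounded by \eqref{length}. An arc in $\X$ satisfies $h\ge\eta ss'$ for some $\eta>0$, and such a bound persists by Lemma \ref{boundary}. For a point $x$ of the arc it gives $|x-p|\ge h\ge\eta s|p-q|/2$ if $s'\ge|p-q|/2$. If $s'<|p-q|/2$, then $|x-p|\ge|p-q|/2$. The same holds with $q$ in place of $p$. Thus Lemma \ref{chord} applies. We conclude that $d/\psi$ is bounded below, that the solution stays embedded, and that arcs stay in $\X$.

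\textbf{Step 2.} Suppose that $T<\infty$. We work in a window $[t_0,T]$ with $t_0>0$ and reference time $T$. The curvature is unbounded, since otherwise Lemma \ref{local} would extend the solution. Given $t_j\uparrow T$ and $x_j\in\gamma_{t_j}$, let $\lambda_j$ be the maximum of $|\kappa|$ over the times $[t_0,t_j]$. Then $\lambda_j\to\infty$. Consider the curves
\[
\lambda_j\bigl(\gamma_{t_j+t/\lambda_j^2}-x_j\bigr),\qquad-\lambda_j^2(t_j-t_0)\le t\le0 .
\]
They have curvature at most one, and they solve \eqref{eq} with coefficients converging to $m=1$, $F=0$ locally in H\"older norms. By the Schauder estimates for \eqref{scalar} and Step 1, a subsequence converges locally in $C^2$ to an ordinary curve shortening flow $(\Sigma_t)_{t\le0}$. The bound on $d/\psi$ shows that the convergence has multiplicity one, that $\Sigma_t$ is connected, and that its intrinsic and Euclidean distances are comparable.

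The limit has at most one end, since $\lambda_j|p-q|\to\infty$. Suppose that it has an end $p_\infty$. This point is fixed, so $\kappa=0$ there. The inequality $h\ge\eta ss'$ becomes $\la x-p_\infty,n\ra\ge cs$, with a unit vector $n$ and $c>0$. Hence the union of $\Sigma_t$ with its reflection in the point $p_\infty$ satisfies the hypotheses of Lemma \ref{liouville}. So every limit is either flat or a shrinking circle.

Choose $(x_j,t_j)$ so that $|\kappa(x_j,t_j)|=\lambda_j$. Then the limit is not flat, so it is a circle. This is impossible for arcs, which proves (ii).

\textbf{Step 3.} Let the curves be closed, and write $L(t)=L(\gamma_t)$. Let $t_j\uparrow T$ be arbitrary, and let $\lambda_j$ be attained at time $t_j'\le t_j$. Step 2, applied at the times $t_j'$, gives $\lambda_jL(t_j')\to2\pi$. By \eqref{length} and $\int\kappa^2\ge4\pi^2/L$ we have $(L^2)'\le-1$ once $L$ is small. Thus $L(t_j)\le L(t_j')$ for large $j$. Every limit taken at the times $t_j$ therefore has finite length, and is a circle. It follows that $L|\kappa|\to2\pi$ uniformly as $t\uparrow T$, and that $L\to0$.

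Consequently $(L^2)'=-2L\int\kappa V\to-8\pi^2$, that is, $L/2\pi\sim\sqrt{2(T-t)}$. Let $A$ be the area and $z(t)$ the centroid of the region enclosed by $\gamma_t$. With $V$ measured outwards,
\[
z'(t)=A^{-1}\int(x-z(t))V\,ds=o\bigl((T-t)^{-1/2}\bigr),
\]
because the corresponding integral vanishes for a shrinking circle. So $z(t)$ has a limit $z_T$, and $|z(t)-z_T|=o(\sqrt{T-t})$. Hence $(\gamma_t-z_T)/\sqrt{2(T-t)}\to S^1$ in $C^2$. Since $\Phi_t\circ\Phi_T^{-1}\to\mathrm{id}$ locally in $C^2$, (i) follows with $z=\Phi_T^{-1}(z_T)$.
\end{proof}

\subsection{\sc Regularization uniformly in the initial arc}
Assume (H3), and let $T_*\in(0,\infty]$ be the lifespan of the closed solution with initial curve $\partial D$.

\begin{theorem}\label{down}
{\rm(i)} If $t>T_*$, the set $\{\Gamma_t:\Gamma_0\in\X\}$ is relatively compact in $\X$.

{\rm(ii)} If $t<T_*$, then $\sup\{L(\Gamma_t):\Gamma_0\in\X\}=\infty$.
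\end{theorem}

Closed solutions will serve as barriers. Let $c_t$ be a closed embedded solution of \eqref{eq} with smooth initial curve, on a compact time interval. Let $r(x,t)$ be its signed distance function, positive outside, truncated smoothly so that it is a nonzero constant on each side of a thin tubular neighbourhood. The function $\HH r$ is Lipschitz in $(x,\tau)$. It vanishes when $x\in c_t$ and $\tau$ is tangent to $c_t$, since $r=0$ along the solution $c_t$. Therefore
\begin{equation}\label{barrier}
|\HH r|\le C_0\bigl(|r|+|\partial_sr|\bigr)\quad\text{in }\bar D .
\end{equation}

\begin{lemma}\label{weighted}
In a window, let $\rho(x,t)$ be $C^2$ in $x\in\bar D$ and $C^1$ in $t$, and suppose that $\HH\rho\le C(\rho+|\partial_s\rho|)$ wherever $\rho>0$. Then for every solution in $\X$, the function $I(t)=\int_{\gamma_t}\rho_+^3\,ds$ satisfies $I'\le C'(I+1)$, where $C'$ does not depend on the solution.
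\end{lemma}

\begin{proof}
We have $I'=\int\bigl(3\rho_+^2(m\partial_s^2\rho+\HH\rho)-\rho_+^3\kappa V\bigr)ds$. Integrate the first term by parts. The two boundary terms are bounded, and $|\partial_sm|\le\ve|\kappa|+C$ along the curve. With \eqref{length} we get
\[
I'\le C+\int\Bigl(-5\rho_+|\partial_s\rho|^2-\tfrac12\rho_+^3\kappa^2+3\ve\rho_+^2|\kappa||\partial_s\rho|+C\rho_+^2|\partial_s\rho|+C\rho_+^3\Bigr)ds .
\]
By Young's inequality the integrand is at most $C'\rho_+^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{down}\,{\rm(i)}]
All bounds in this proof are uniform in $\Gamma_0\in\X$.

\textbf{Step 1.} Let $c_t$ be the solution starting from $\partial D$, and let $t_1<T_*$. By \eqref{barrier}, Lemma \ref{weighted} applies to $\rho=r$ in each of finitely many windows covering $[0,t_1]$. A change of window changes $I$ by a bounded factor. Moreover $I(0)=0$, because $\Gamma_0\subset\bar D$. Thus at time $t_1$ the length of the arc outside any given neighbourhood of the closed region bounded by $c_{t_1}$ is bounded.

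\textbf{Step 2.} Use a window around $T_*$. By Theorem \ref{main}(i), $c_t$ shrinks to a point $z$ in these coordinates. For small $a>0$ choose $t_1<T_*$ in the window such that $c_{t_1}\subset B_{a/2}(z)$, and put
\[
\rho=|x-z|^2+(t-t_1)-a^2,\qquad t\ge t_1 .
\]
By \eqref{Hrho}, $\HH\rho\le1-2m+C|x-z|$. This is negative for $|x-z|\le a_0$, where $a_0>0$ does not depend on $a$. If $a<a_0/2$, then $\rho\ge a_0^2/2$ for $|x-z|\ge a_0$. So Lemma \ref{weighted} applies, and $I(t_1)$ is bounded by Step 1. For $t>T_*+a^2$ the function $\rho$ has a positive lower bound. Hence $L(\gamma_t)$ is bounded for all such $t$ in the window. Since $a$ is arbitrarily small, \eqref{length} shows that $L(\Gamma_t)$ is bounded for every $t>T_*$.

\textbf{Step 3.} Fix $t>T_*$, a window contained in $(T_*,t)$, and a sequence $\gamma^n$ of solutions in $\X$. By Step 2 and \eqref{length}, there are times $t_n$ in the first half of the window at which $L+\int\kappa^2ds$ is bounded. The curves $\gamma^n_{t_n}$ are then bounded in $C^{1,1/2}$, and their lengths are at least $|p-q|$. Along a subsequence $t_n\to t_\infty$, and $\gamma^n_{t_n}$ converges in $C^1$ to an immersed arc. By Lemma \ref{local}, a further subsequence converges in $C^2$, locally uniformly on an interval $(t_\infty,t_\infty+\delta)$ within the window, to an immersed solution $\gamma$ in $\bar D$. By Lemma \ref{boundary} with $\eta=0$, its curves meet $\partial D$ only at their ends, and do so transversally.

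We claim that they are embedded. Suppose that $\gamma(s_1)=\gamma(s_2)$ at some time, with arclength parameters $s_1<s_2$. Both parameters are interior. The two branches are tangent, since a transversal crossing would persist for $\gamma^n$. In a space-time neighbourhood they are graphs over one segment. These graphs are ordered, because the corresponding branches of $\gamma^n$ are disjoint. By the strong maximum principle they coincide at the given time. Thus, for one choice of sign, $\gamma(s_1-\varsigma)=\gamma(s_2\mp\varsigma)$ for small $\varsigma\ge0$. The two parameters stay distinct as $\varsigma$ grows, so the same argument continues this identity until one of them reaches an end. Then $p$ or $q$ is a double point, which is impossible.

So the subsequence converges in $\X$ at a time before $t$. By Theorem \ref{main}(ii) it converges in $\X$ at time $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{down}\,{\rm(ii)}]
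We construct spirals which cannot unwind before a given time $t_1<T_*$. We use the reference time $0$ throughout, as \eqref{window} is not needed.

\textbf{Step 1.} Let $\chi$ be an orientation preserving diffeomorphism from the closed unit disc onto $\bar D$ with $\chi(-1,0)=p$ and $\chi(1,0)=q$. By continuous dependence we can choose $\varrho_1<\varrho_2<\varrho_3<1$ so that the solutions $c_t^i$ starting from $\chi(\partial B_{\varrho_i})$, $i=1,2$, exist on $[0,t_1]$. They stay disjoint and in $D$. Let $K_t$ be the closed region bounded by $c^1_t$, and let $z(t)\in\inte K_t$ be a smooth path with $z(0)=\chi(0)$.

Fix a smooth function $\zeta$ which equals $1$ on $[0,\varrho_3]$ and $0$ near $1$, and an integer $N$. For $|y|\le\varrho_3$ take the circular arc (or segment) from $(-1,0)$ through $(0,y)$ to $(1,0)$. Apply to it the twist $(\varrho,\vartheta)\mapsto(\varrho,\vartheta+2\pi N\zeta(\varrho))$ in polar coordinates, and then $\chi$. This gives a continuous family of initial arcs in $\X$. The two arcs with $y=\pm\varrho_3$ miss $K_0$ and have it on opposite sides. By the maximum principle this remains true for $K_t$. So for some $y$ the solution passes through $z(t_1)$ at time $t_1$. Let $\gamma(u,t)$ parametrize this solution on $\mathcal R=[0,1]\times[0,t_1]$. The constants below do not depend on $N$.

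\textbf{Step 2.} Let $O=\{(u,t)\in\mathcal R:\gamma(u,t)\in\inte K_t\}$. Every component of $O$ meets $\{t=0\}$. Otherwise $e^{-2C_0t}r$, with $r$ the function belonging to $c^1_t$, would attain a negative minimum on that component at a positive time, contrary to \eqref{barrier}. Since $O\cap\{t=0\}$ is an interval, $O$ is connected, and it joins the bottom of $\mathcal R$ to the top.

Let $U$ be the component of $\{(u,t):\gamma(u,t)\notin K_t\}$ which contains the side $\{u=0\}$. Since $O$ separates the two sides of $\mathcal R$, the set $U\cap\{t=0\}$ is exactly the part of the initial arc between $p$ and $K_0$. A simple closed polygon in $U\cap\inte\mathcal R$ encloses no point of $O$, and hence no zero of $\gamma-z$. Therefore $\vartheta=\arg(\gamma(u,t)-z(t))$ has a continuous branch on $U$, which we normalize by $|\vartheta(0,0)|\le\pi$. On $U$ the distance $|\gamma-z|$ is bounded below. So by \eqref{Hrho},
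\begin{equation}\label{angle}
|\vartheta(0,t)|\le C,\qquad|\partial_s\vartheta|+|\HH\vartheta|\le C\quad\text{on }U .
\end{equation}

\textbf{Step 3.} Now let $r$ belong to $c_t^2$, and put $\rho=Me^{C_0t}r$. Choose $M$ so large that the tube $\{|\rho|\le\pi/2\}$ misses $K_t$ and $\partial D$, and lies in $\chi(B_{\varrho_3})$ at time $0$. By \eqref{barrier}, $\operatorname{sgn}(\rho)\,\HH\rho\ge-C_0|\partial_s\rho|$. On $U\cap\{|\rho|<\pi/2\}$ consider
\[
Z=\vartheta-\log\cos\rho+\Lambda t .
\]
Since $U\cap\{|\rho|\le\pi/2\}$ is compact, $Z$ attains its minimum. At a minimum with $t>0$ we would have $\tan\rho\,\partial_s\rho=-\partial_s\vartheta$, and so
\begin{align*}
0\ge\HH Z&=\Lambda+\HH\vartheta+\tan\rho\,\HH\rho-m(1+\tan^2\rho)|\partial_s\rho|^2\\
&\ge\Lambda-C-C_0|\partial_s\vartheta|-m\bigl(|\partial_s\rho|^2+|\partial_s\vartheta|^2\bigr).
\end{align*}
By \eqref{angle} this is false for a large $\Lambda$ independent of $N$. The minimum is thus attained at $t=0$, where $Z\ge\vartheta\ge2\pi N-C$ by construction.

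At time $t_1$, the part of the arc from $p$ to its first point in $K_{t_1}$ belongs to $U$ and crosses $c^2_{t_1}$. At the crossing $\rho=0$, so $\vartheta\ge2\pi N-C-\Lambda t_1$. By \eqref{angle} the length of this part tends to infinity with $N$.
\end{proof}

\section{Application: Curve Shortening Flow in a Brownian Velocity Field}

\subsection{\sc The Gage--Hamilton--Grayson theorem}
Let $B^k$, $k\ge1$, be independent Brownian motions. Let $\xi_k$, $k\ge0$, be smooth vector fields on $\R^2$ such that
\begin{equation}\label{fields}
\sup_{x\in\R^2}\sum_{k\ge0}|\nabla^j\xi_k(x)|^2<\infty\qquad\text{for every }j\ge0 .
\end{equation}
The equation $d\Phi=\xi_0(\Phi)\,dt+\sum_k\xi_k(\Phi)\circ dB^k$ then generates a flow of smooth diffeomorphisms with stationary independent increments. Its spatial derivatives are locally H\"older continuous in time with every exponent below $1/2$ \cite[Section 4.6]{Ku}. So (H1) holds almost surely. The moment estimates for the derivative flows depend only on the bounds \eqref{fields}. Hence the supremum of $|(\nabla\Phi_t)^{-1}|^3|\nabla^2\Phi_t|$ over $t\le S$ and a unit square has moments of all orders, uniformly in the square. The Borel--Cantelli lemma gives (H2).

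We solve \eqref{model} by applying Definition \ref{def} to each path. By continuous dependence on $\Phi|_{[0,t]}$, the solution is adapted and its lifespan is a stopping time. This is the usual meaning of \eqref{model}. Indeed, for an adapted parametrization $\gamma$, the It\^o--Wentzell formula shows that $X=\Phi_t(\gamma(u,t))$ satisfies
\[
dX=\nabla\Phi_t(\gamma)\,\partial_t\gamma\,dt+\xi_0(X)\,dt+\sum_k\xi_k(X)\circ dB^k .
\]

\begin{theorem}\label{grayson}
Assume \eqref{fields}. Almost surely, the conclusions of Theorem \ref{main}{\rm(i)} hold for all closed embedded $C^2$ initial curves. Let $\Gamma_0$ enclose the area $A_0$. If \eqref{M} holds, then $\E T\le A_0/2\pi$, so the curve almost surely shrinks to a round point in finite time. If all $\xi_k$ are divergence free, then $T=A_0/2\pi$ almost surely.
\end{theorem}

We need the evolution of area and length. For a closed curve $\Gamma$ let $E$ be the enclosed region. For arcs fix one component $\partial^-D$ of $\partial D\setminus\{p,q\}$, of total curvature $k_0$. For $\Gamma\in\X$ let $E$ be the region between $\Gamma$ and $\partial^-D$, and let $\alpha(\Gamma)$ be the sum of the interior angles of $E$ at $p$ and $q$. From now on $\kappa$, $\tau$ and $s$ refer to $\Gamma_t$ itself.

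\begin{lemma}\label{ito}
For a closed embedded solution before time $T$, and for a solution in $\X$,
\begin{align}
d|E_t|&=\Bigl(j_t+\int_{E_t}\dv\bar\xi\,dx\Bigr)dt+\sum_k\Bigl(\int_{E_t}\dv\xi_k\,dx\Bigr)dB^k,\label{area}\\
dL(\Gamma_t)&=\Bigl(b_t-\int_{\Gamma_t}\kappa^2ds\Bigr)dt+\sum_k\Bigl(\int_{\Gamma_t}\la\tau,\nabla\xi_k\,\tau\ra\,ds\Bigr)dB^k.\label{itolength}
\end{align}
Here $|b_t|\le CL(\Gamma_t)$ with a deterministic $C$. Moreover $j_t=-2\pi$ for closed curves, and $j_t=k_0-\alpha(\Gamma_t)$ for arcs.
\end{lemma}

\begin{proof}
The area is the integral of $J_t=\det\nabla\Phi_t$ over $\Phi_t^{-1}(E_t)$. The length is the integral over $\gamma_t$ of $|Y_t|$, where $Y_t=\nabla\Phi_t\,e$ and $e$ is the unit tangent of $\gamma_t$. For fixed $x$ and $e$, It\^o's formula gives, with $\hat Y=Y/|Y|$,
\begin{align*}
dJ&=J\Bigl(\dv\bar\xi(\Phi)\,dt+\sum_k\dv\xi_k(\Phi)\,dB^k\Bigr),\\
d|Y|&=|Y|\Bigl(O(1)\,dt+\sum_k\la\hat Y,\nabla\xi_k(\Phi)\hat Y\ra\,dB^k\Bigr).
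\end{align*}
After localization, partition a compact subinterval of $(0,T)$. Split each increment over $[t_i,t_{i+1}]$ into two parts: the change of $\Phi$ with $\gamma$ frozen at time $t_i$, and the change of $\gamma$ with $\Phi$ frozen at time $t_{i+1}$. The sums of the first parts converge in probability to the terms containing the fields, including $b_t$. By the continuity required in Definition \ref{def}, the sums of the second parts converge pathwise. Their limits are the time integrals of the first variations of area and length in the direction $\vec\kappa_{\Gamma_t}$. These variations are $j_t$, by the Gauss--Bonnet formula, and $-\int\kappa^2ds$. Finally let the left end of the interval tend to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{grayson}]
The first claim is Theorem \ref{main}(i). Under \eqref{M}, the process $|E_t|+2\pi t$ is a nonnegative local martingale on $[0,T)$ by \eqref{area}. Optional stopping and monotone convergence give $2\pi\E T\le A_0$. For divergence free fields this process is constant. So $T<\infty$, and $|E_t|\to0$ as $t\uparrow T$ gives $2\pi T=A_0$.
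\end{proof}

\subsection{\sc Markovian solutions for pinned arcs}
Assume in addition that
\begin{equation}\label{tangent}
\text{every $\xi_k$, $k\ge0$, is tangent to $\partial D$ and vanishes at $p$ and $q$.}
\end{equation}
This includes all fields which vanish on $\partial D$, and it implies (H3). Extend the Brownian motions to negative times. For $t_0\le t$, let $\phi_{t_0,t}:\X\to\X$ be the continuous solution map of Theorem \ref{main}(ii) for the flow started at time $t_0$.

\begin{proposition}\label{markov}
Under \eqref{fields} and \eqref{tangent}, $P_t\varphi(\Gamma)=\E\varphi(\phi_{0,t}\Gamma)$ defines a Feller semigroup on $\X$. If \eqref{M} holds in $D$, then $\E T_*\le|D|/2\pi$. If all $\xi_k$ are divergence free in $D$, then almost surely $\phi_{0,t}(\X)$ is relatively compact for every $t>|D|/2\pi$, and contains arbitrarily long arcs for every $t<|D|/2\pi$.
\end{proposition}

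\begin{proof}
By uniqueness, $\phi_{t_0,t_2}=\phi_{t_1,t_2}\circ\phi_{t_0,t_1}$. The map $\phi_{t_0,t_1}$ depends only on the Brownian increments over $[t_0,t_1]$. This gives the Markov property, and the continuity of $\phi_{0,t}$ gives the Feller property. The solution starting from $\partial D$ stays in $\bar D$. So the remaining claims follow from the proof of Theorem \ref{grayson} and from Theorem \ref{down}.
\end{proof}

\section{Ergodicity for Fields that are Incompressible in the Mean}

For $\Gamma,\Gamma'\in\X$ let $d_A(\Gamma,\Gamma')=|E\,\triangle\,E'|$ be the area between the two arcs. This is a continuous metric on $\X$, which for graphs is the $L^1$ distance.

\begin{theorem}\label{ergodic}
Assume \eqref{fields} and \eqref{tangent}, and let \eqref{M} hold in $D$. Then $(P_t)$ has a unique invariant probability measure $\mu$ on $\X$, and there are constants $C,c>0$ such that the following statements hold.
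\begin{itemize}
\item[(i)] For all $t\ge0$,
\[
\E\sup_{\Gamma,\Gamma'\in\X}d_A(\phi_{0,t}\Gamma,\phi_{0,t}\Gamma')\le Ce^{-ct}.
\]
\item[(ii)] If $\varphi$ is $1$-Lipschitz for $d_A$, then $\sup_{\Gamma\in\X}|P_t\varphi(\Gamma)-\int\varphi\,d\mu|\le Ce^{-ct}$. For every bounded continuous $\varphi$ on $\X$ this supremum tends to zero.
\item[(iii)] There is a random arc $\Gamma^*$ with law $\mu$ such that almost surely $\phi_{-t,0}\Gamma\to\Gamma^*$ as $t\to\infty$, uniformly in $\Gamma\in\X$. The convergence holds in $C^2$, and it is exponentially fast in $C^1$.
\item[(iv)] If all $\xi_k$ are divergence free in $D$, then $\int L^n\,d\mu<\infty$ for every $n$, and $\int(\int_\Gamma\kappa^2ds)\,\mu(d\Gamma)<\infty$.
\end{itemize}
\end{theorem}

\begin{remark}
Condition \eqref{M} cannot simply be dropped. Take two smooth arcs in $\X$ which meet only at $p$ and $q$ and are straight near these points. Let $\xi_0$ have compact support in $D$ and equal $-\vec\kappa$ on both arcs, and let all other $\xi_k$ vanish on them. Then both arcs are stationary.
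\end{remark}

Write $\Gamma\prec\Gamma'$ if $E\subset E'$, the two arcs meet only at $p$ and $q$, and their tangents differ at both points. This relation is open in $C^1$, and it implies $\alpha(\Gamma)<\alpha(\Gamma')$. It is preserved by the flow. Indeed, at a first time of failure the arcs would be tangent at an interior point or at an end, contrary to the strong maximum principle or to Hopf's lemma.

By \eqref{area}, the area between two ordered arcs decreases on average at the rate $\alpha(\Gamma'_t)-\alpha(\Gamma_t)$. To compare this rate with the area itself, we use a one-dimensional case of the boundary Harnack inequalities of \cite{FSY,HPS}. We include a short proof.

\begin{lemma}\label{harnack}
Let $w$ be a classical solution of $w_t=aw_{xx}+bw_x+c_*w$ on $[0,1]\times[0,\delta]$ which is positive for $0<x<1$ and zero for $x=0,1$. Suppose that $a\ge1/\Lambda$, and that $a,b,c_*$ have $C^{\beta,\beta/2}$ norms at most $\Lambda$. Then $w_x(0,\delta)\ge c\max_xw(x,\delta)$, where $c=c(\Lambda,\beta,\delta)>0$.
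\end{lemma}

\begin{proof}
Multiplying $w$ by $e^{-\Lambda t}$, we may assume that $c_*\le0$. Then $\max_xw$ is nonincreasing in time. Normalize it to be $2$ at time $\delta/2$, attained at $x_0$. We shall bound $|w_x(\cdot,\delta)|$ from below at both ends, so by symmetry we may assume $x_0\le1/2$. By the maximum principle, $(x_0,\delta/2)$ is joined to $\{t=0\}$ by a path in $\{w>1,\ t\le\delta/2\}$.

Let $w_1$ solve the equation with $w_1(0,t)=(t/\delta)^2$, and with zero data at $x=1$ and at $t=0$. Then $0\le w_1\le1$. Comparison in the region to the right of the path gives $w\ge w_1$ on $[1/2,1]\times\{\delta/2\}$. Let $w_2$ solve the equation for $t\ge\delta/2$ with zero boundary data, starting from a fixed smooth nonzero function with values in $[0,1]$ and support in $[1/2,3/4]$.

By the strong maximum principle, $w_1\ge c_1>0$ on $[1/2,3/4]\times\{\delta/2\}$. By Hopf's lemma, $|\partial_xw_2(\cdot,\delta)|\ge c_2>0$ at both ends. These constants are uniform over the admissible coefficients, by the Schauder estimates and compactness. Since $w\ge c_1w_2$ for $t\ge\delta/2$, the claim follows.
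\end{proof}

Put $S=|D|/\pi$. By Proposition \ref{markov} and Markov's inequality,
\begin{equation}\label{half}
\PP(T_*<S)\ge1/2 .
\end{equation}

\begin{proposition}\label{gap}
On the event $\{T_*<S\}$,
\[
g:=\inf\Bigl\{\frac{\alpha(\Gamma'_t)-\alpha(\Gamma_t)}{d_A(\Gamma_t,\Gamma'_t)}:\ \Gamma_0\prec\Gamma_0',\ S\le t\le S+1\Bigr\}>0 .
\]
\end{proposition}

\begin{proof}
Fix the path $\Phi$. Suppose that the quotient tends to zero along ordered pairs of solutions $\Gamma^n\prec\Gamma'^n$ and times $t_n\to\bar t$. Choose $t_0\in(T_*,S)$. By Theorem \ref{down}(i) and continuous dependence, we may assume that both sequences converge for $t\ge t_0$ to solutions $\Gamma_t,\Gamma'_t$ in $\X$. These satisfy $E_t\subset E'_t$. Since $d_A\le|D|$, the numerators tend to zero, so $\Gamma_{\bar t}$ and $\Gamma'_{\bar t}$ have the same tangent at $p$. By Hopf's lemma they coincide near $p$. The strong maximum principle, applied at the end of their maximal common initial subarc, shows that $\Gamma_{\bar t}=\Gamma'_{\bar t}$.

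Hence for small $\delta$, large $n$ and $|t-\bar t|\le2\delta$, both pulled back arcs are normal graphs over one fixed smooth arc. The graph functions solve \eqref{scalar} and are bounded in $C^{2+\beta,1+\beta/2}$. Their difference $w_n$, taken with the appropriate sign, satisfies the hypotheses of Lemma \ref{harnack} on $[t_n-\delta,t_n]$, uniformly in $n$. So at time $t_n$,
\[
\alpha(\Gamma'^n)-\alpha(\Gamma^n)\ge c\,\partial_xw_n(0)\ge c'\max_xw_n\ge c''d_A(\Gamma^n,\Gamma'^n),
\]
with positive constants independent of $n$. This is a contradiction.
\end{proof}

\begin{proposition}\label{contraction}
There are $C,c>0$ such that $\E\,d_A(\Gamma_t,\Gamma'_t)\le Ce^{-ct}d_A(\Gamma_0,\Gamma_0')$ whenever $\Gamma_0\prec\Gamma_0'$.
\end{proposition}

\begin{proof}
Let $A_t=|E'_t\setminus E_t|>0$. By \eqref{area} and \eqref{M},
\[
dA_t=-\bigl(\alpha(\Gamma'_t)-\alpha(\Gamma_t)\bigr)dt+A_t\sum_k\sigma_k(t)\,dB^k,\qquad\sigma_k=\frac1{A_t}\int_{E'_t\setminus E_t}\dv\xi_k\,dx .
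\]
By Jensen's inequality and \eqref{fields}, $\sum_k\sigma_k^2\le C_2$ for a deterministic $C_2$. Let $\mathcal E_t$ be the stochastic exponential of $\sum_k\int\sigma_k\,dB^k$. Then $\E\mathcal E_t=1$, $\E\mathcal E_t^{-1}\le e^{C_2t}$, and
\[
A_t=A_0\,\mathcal E_t\exp\Bigl(-\int_0^t\frac{\alpha(\Gamma'_u)-\alpha(\Gamma_u)}{A_u}\,du\Bigr).
\]
In particular $\E A_t\le A_0$.

The infimum $g$ is measurable, since it may be taken over a countable dense set. By \eqref{half} and Proposition \ref{gap} there is $g_0>0$ such that the event $G=\{g\ge g_0\}$ has probability at least $1/4$. This event does not depend on the initial arcs. The Cauchy--Schwarz inequality gives
\[
\E[\mathcal E_{S+1}\mathbf 1_G]\ge\PP(G)^2/\E\mathcal E_{S+1}^{-1}\ge\tfrac1{16}e^{-C_2(S+1)}.
\]
Therefore
\[
\E A_{S+1}\le\Bigl(1-\tfrac1{16}(1-e^{-g_0})e^{-C_2(S+1)}\Bigr)A_0 .
\]
Since the order is preserved, we can iterate this bound by the Markov property of the pair.
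\end{proof}

\begin{proof}[Proof of Theorem \ref{ergodic}]
\textbf{Step 1.} Let $\chi$ be as in the proof of Theorem \ref{down}(ii). Let $\Gamma^{-,n}\prec\Gamma^{+,n}$ be the images under $\chi$ of the two circular arcs from $(-1,0)$ to $(1,0)$ through the points $(0,\pm(1-1/n))$, $n\ge2$. Every $\Gamma\in\X$ satisfies $\Gamma^{-,n}\prec\Gamma\prec\Gamma^{+,n}$ for all large $n$. Hence the supremum in (i) is at most
\[
\liminf_{n\to\infty}d_A(\phi_{0,t}\Gamma^{-,n},\phi_{0,t}\Gamma^{+,n}).
\]
Fatou's lemma and Proposition \ref{contraction} give (i).

\textbf{Step 2.} Let $\mathcal K_t$ be the closure of $\phi_{-t,0}(\X)$ in $\X$. These sets decrease as $t$ increases. For $n\ge1$ consider the event that the closed solution starting from $\partial D$ at time $-nS$ disappears before time $-(n-1)S$. These events are independent, and each has probability at least $1/2$ by \eqref{half}. Almost surely one of them occurs, and then $\mathcal K_t$ is compact for all large $t$ by Theorem \ref{down}(i).

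By (i) and stationarity, the $d_A$-diameter of $\mathcal K_t$ has expectation at most $Ce^{-ct}$. By the Borel--Cantelli lemma and monotonicity, it is almost surely $O(e^{-ct/2})$. So $\bigcap_t\mathcal K_t$ consists of a single arc $\Gamma^*$. By compactness, $\mathcal K_t$ eventually lies in any given $C^2$ neighbourhood of $\Gamma^*$. For large $t$, all arcs of $\mathcal K_t$ are thus normal graphs over one smooth embedded arc, with bounded $C^2$ norms. The difference $w$ of two graph functions satisfies $\|w\|_{L^1}\le Cd_A$, and $\|w\|_{C^1}\le C\|w\|_{L^1}^{1/3}\|w\|_{C^2}^{2/3}$. This proves the convergence statements in (iii).

Let $\mu$ be the law of $\Gamma^*$. The arc $\phi_{0,t}\Gamma^*=\lim_{t'\to\infty}\phi_{-t',t}\Gamma$ also has law $\mu$, and $\Gamma^*$ is independent of $\phi_{0,t}$. So $\mu$ is invariant. Moreover,
\[
\sup_{\Gamma\in\X}\Bigl|P_t\varphi(\Gamma)-\int\varphi\,d\mu\Bigr|\le\E\sup_{\Gamma\in\mathcal K_t}|\varphi(\Gamma)-\varphi(\Gamma^*)| .
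\]
This gives (ii), and with it the uniqueness of $\mu$.

\textbf{Step 3.} Let the fields be divergence free in $D$. Then $T_*=S/2$, so $L^*=\sup_{\Gamma\in\X}L(\phi_{0,S}\Gamma)$ is almost surely finite. By \eqref{itolength} and Gronwall's lemma, $\E L(\Gamma_S)^{2n}\le C_n^2L(\Gamma_0)^{2n}$. The Cauchy--Schwarz inequality gives, for every $R$,
\[
\E L(\Gamma_S)^n\le R^n+C_n\,\PP(L^*>R)^{1/2}\,L(\Gamma_0)^n .
\]
Choose $R$ so that $C_n\PP(L^*>R)^{1/2}\le1/2$. Iteration yields $\limsup_{i\to\infty}\E L(\Gamma_{iS})^n\le2R^n$. Applying (ii) to bounded truncations of $L^n$, we obtain $\int L^nd\mu\le2R^n$. Finally, take expectations in \eqref{itolength} for the stationary solution. This gives $\int(\int_\Gamma\kappa^2ds)\,\mu(d\Gamma)\le C\int L\,d\mu$, and (iv) is proved.
\end{proof}

\end{document}
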